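\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\title{Sharp dimension-free bounds for the Riesz vector beyond Poisson weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract.} We bound the Riesz vector of $\R^n$ on $L^p(\omega)$, $1<p<\infty$, by the optimal power of the classical Muckenhoupt characteristic over balls, with a constant independent of $n$. In particular, the linear $A_2$ bound is dimension-free.\\
On complete manifolds with non-negative Bakry-Emery curvature, we prove the same estimate for a time-averaged heat characteristic. It is dominated by the Poisson characteristic and is finite for more weights, already in the Gauss space.

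\section{Introduction}

On a complete Riemannian manifold $X$ with measure $d\mu_\varphi=e^{-\varphi}d\mu$, the Bakry-Riesz vector is $\mathcal R_\varphi=d\circ(-\Delta_\varphi)^{-1/2}$, where $\Delta_\varphi=\Delta-\nabla\varphi\cdot\nabla$. For $X=\R^n$ and $\varphi=0$ it is the vector $\mathcal R$ of the $n$ Riesz transforms. We study its norm on $L^p(\omega)$ when $\Ric_\varphi=\Ric+\nabla^2\varphi\ge0$. Put
\[
\sigma=\omega^{-1/(p-1)},\qquad \alpha=\max\{1,1/(p-1)\}.
\]

Two kinds of estimates with the optimal exponent $\alpha$ are known. The first uses Muckenhoupt's characteristic
\[
Q_p(\omega)=\sup_{B\text{ ball}}\ \langle\omega\rangle_B\langle\sigma\rangle_B^{p-1},
\]
where $\langle\cdot\rangle_B$ is the average over $B$, and its constant depends on the dimension. The second is dimension-free, but uses the characteristic $\widetilde Q_p(\omega)$ defined by Poisson averages, which is infinite for many Muckenhoupt weights. We show that on $\R^n$ one can have both advantages:
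\begin{equation}\label{mainE}
\|\mathcal R\|_{L^p(\omega)\to L^p(\omega)}\le C_p\,Q_p(\omega)^{\alpha}.
\end{equation}
On manifolds we show
\begin{equation}\label{mainM}
\|\mathcal R_\varphi\|_{L^p(\omega)\to L^p(\omega)}\le C_p\,\widehat Q_p(\omega)^{\alpha},
\end{equation}
where $\widehat Q_p$ is defined by the averages $\frac1{3t}\int_t^{4t}e^{s\Delta_\varphi}ds$. In both estimates $C_p$ depends on $p$ alone. The new features are these:
\begin{enumerate}[a)]
\item To our knowledge, \eqref{mainE} is the first dimension-free bound for $\mathcal R$ by any function of $Q_p(\omega)$. The exponent is optimal for every $p$.
\item We always have $\widehat Q_p\le7^p\widetilde Q_p$. Hence \eqref{mainM} contains the Poisson estimates for $\mathcal R_\varphi$, up to the value of $C_p$.
\item Estimate \eqref{mainM} applies to strictly more weights, including all Muckenhoupt weights when $\varphi=0$. The measure $\mu_\varphi$ need not be finite.
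\end{enumerate}

The sharp bound in terms of $Q_p$ is due to Petermichl \cite{P} for the Riesz transforms, to Hyt\"onen \cite{H} for Calder\'on-Zygmund operators, and to Bernicot-Frey-Petermichl \cite{BFP} on manifolds. The dimension-free Poisson bound was proved on $\R^n$ by Domelevo-Petermichl-Wittwer \cite{DPW}, who also showed that the Poisson $A_2$ class is smaller than $A_2$ when $n\ge2$. Dahmani \cite{D} obtained it for $p=2$ on manifolds of finite measure with $\Ric_\varphi\ge0$. Domelevo-Petermichl-\v Skreb \cite{DPS} extended her estimate to all $p$. These three papers are the closest to the present one.

Heat characteristics were used by Petermichl-Volberg \cite{PV} for the Beurling-Ahlfors operator. Slavin-Zatitskii \cite{SZ} compared heat averages with ball averages for BMO, losing a factor $\sqrt n$. The recent dimension-free weak type inequality of Ouyang-Spector-Stockdale \cite{OSS} is unweighted, and we do not use it.

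Following Gundy-Varopoulos \cite{GV}, we pair two martingales. We control the pairing by sparse stopping times, as in \cite{L,DPS}, and then use a martingale form of the mixed $A_p$-$A_\infty$ estimate of \cite{HP,HL}. What changes is the underlying process. For \eqref{mainM} it is a diffusion whose lifetime is revealed one binary digit at a time. For \eqref{mainE} it is a random walk whose steps are essentially uniform in balls of geometrically decreasing radii.

We do not bound the martingale $A_p$ characteristic of this walk by $C_pQ_p$. We show instead that, wherever it exceeds $Q_p$, the $A_\infty$ ratios of $\omega$ and $\sigma$ drop by enough to compensate. This is Proposition \ref{key}, the main new step.

\section{Development}

\subsection{Setting and notations}

The manifold $X$ is connected, complete and without boundary, $\varphi\in C^2(X)$, and $\Ric_\varphi\ge0$. Let $H_t=e^{t\Delta_\varphi}$ and $P_t=\exp(-t(-\Delta_\varphi)^{1/2})$. Let $\vec H_t$ be the heat semigroup of the weighted Hodge Laplacian on $1$-forms. The operator $\mathcal R_\varphi$ is an $L^2$ isometry on $(\ker\Delta_\varphi)^\perp$, and we set it equal to $0$ on $\ker\Delta_\varphi$. Put
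\[
S_t=\frac1t\int_t^{2t}H_s\,ds,\qquad \vec S_t=\frac1t\int_t^{2t}\vec H_s\,ds,\qquad M_t=\frac1{3t}\int_t^{4t}H_s\,ds.
\]
A weight is a measurable function with $0<\omega<\infty$ almost everywhere. We define
\[
\widehat Q_p(\omega)=\sup_{x,t}M_t\omega(x)\,(M_t\sigma(x))^{p-1},\qquad
\widetilde Q_p(\omega)=\sup_{x,t}P_t\omega(x)\,(P_t\sigma(x))^{p-1}.
\]
If one of these is finite, then $\omega$ and $\sigma$ are locally integrable. We write $L^p(\omega)$ for $L^p(\omega\,d\mu_\varphi)$.

\begin{remark}
Functions and forms are real; the complex case follows by separating real and imaginary parts. Matrices carry the Hilbert-Schmidt norm. The letter $C$ stands for constants that depend only on $p$, unless we say otherwise.
\end{remark}

\subsection{Preliminaries}

\begin{lemma}\label{semi}
For $t>0$, $f\in C_c^\infty(X)$ and $\vec g\in C_c^\infty(T^*X)$:
\begin{enumerate}[a)]
\item $H_t1=1$, $dH_tf=\vec H_tdf$, and $|\vec H_t\vec g|\le H_t|\vec g|$.
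\item $M_th\le7P_{2\sqrt t}\,h$ for $h\ge0$. Hence $\widehat Q_p(\omega)\le7^p\widetilde Q_p(\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item a) is due to Bakry \cite{Ba}. By density, the commutation extends to the domain of $(-\Delta_\varphi)^{1/2}$ and the domination to $L^2$. For b), subordination gives
\[
P_{2\sqrt t}=\int_0^\infty\sqrt{t/\pi}\,s^{-3/2}e^{-t/s}H_s\,ds,
\]
and this density is at least $1/(21t)$ on $[t,4t]$.
\end{proof}

A probability measure $\nu$ on $\R^n$ satisfies $LS(\varsigma)$ if $\operatorname{Ent}_\nu(h^2)\le2\varsigma\int|\nabla h|^2d\nu$ for all bounded Lipschitz $h$. We use two known consequences: a) is from Bobkov-G\"otze \cite{BG}, and b) is from Bobkov-Gentil-Ledoux \cite{BGL}.

\begin{lemma}\label{LS}
Let $\nu$ satisfy $LS(\varsigma)$, and let $h,h_1,h_2$ be bounded and continuous, with $h$ Lipschitz.
\begin{enumerate}[a)]
\item $\int\exp(h-\int h\,d\nu)\,d\nu\le\int\exp(\varsigma|\nabla h|^2)\,d\nu$.
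\item If $h_1(c)\le h_2(c')+|c-c'|^2/(2\varsigma)$ for all $c,c'$, then $\log\int e^{h_1}d\nu\le\int h_2\,d\nu$.
\end{enumerate}
\end{lemma}

Let $\B\subset\R^n$ be the centered ball of radius $\sqrt n$. Throughout, $\Theta,\Theta_i$ are uniform on $\B$ and $\Gamma,\Gamma_i$ are standard Gaussian vectors, all independent.

The laws of $\Gamma$ and $\Theta$ both satisfy $LS(1)$. For $\Theta$, this follows from the Bakry-Emery criterion: $\Theta$ is the projection of a uniform point on the sphere of radius $\sqrt n$ in $\R^{n+2}$, whose Ricci curvature is $1$. The constant $\varsigma$ scales like a variance and adds under convolution (see \cite[Chapter 5]{book} for these facts). So, for $0<\varepsilon\le1/2$, the law $\nu$ of
\[
\Xi=\varepsilon\Gamma_0+\sum_{i\ge1}\varepsilon^i(\Theta_i+\varepsilon\Gamma_i)
\]
satisfies $LS(3\varepsilon^2)$. The value of $\varepsilon$ is fixed in Proposition \ref{key} and depends only on $p$. We set
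\[
\Phi_rf(x)=\E f\big(x+r(\Theta_0+\Xi)\big),
\]
and let $\Phi_r$ act componentwise on vector fields.

\section{Bilinear embeddings and their corollary}

The next two theorems are proved in Sections \ref{proofs} and \ref{enlarge}. In both, $1<p<\infty$, and $f$ and $\vec g$ are smooth with compact support.

\begin{theorem}\label{thmM}
Suppose that $\Ric_\varphi\ge0$ and $\widehat Q_p(\omega)<\infty$. Then
\begin{multline*}
\int_0^\infty\!\!\int_0^t\!\int_X|d(I+H_t)H_uS_tf|\,|(I-\vec H_t)\vec H_u\vec S_t\vec g|\,d\mu_\varphi\,du\,\frac{dt}{t^{3/2}}\\
\le C\,\widehat Q_p(\omega)^\alpha\|f\|_{L^p(\omega)}\|\vec g\|_{L^{p'}(\sigma)}.
\end{multline*}
\end{theorem}

\begin{theorem}\label{thmE}
Suppose that $X=\R^n$, $\varphi=0$ and $Q_p(\omega)<\infty$. Then
\[
\int_0^\infty\!\!\int_{\R^n}|\nabla^2\Phi_rf|\,|\nabla\Phi_r\vec g|\,r^2\,dx\,dr\le C\,Q_p(\omega)^\alpha\|f\|_{L^p(\omega)}\|\vec g\|_{L^{p'}(\sigma)}.
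\]
\end{theorem}

\begin{corollary}\label{coro}
Estimate \eqref{mainM} holds under the hypotheses of Theorem \ref{thmM}. Estimate \eqref{mainE} holds under those of Theorem \ref{thmE}.
\end{corollary}

\begin{proof}
By duality and density, it suffices to bound $\langle\mathcal R_\varphi f,\vec g\rangle$ for test functions. In Theorem \ref{thmM}, replace the product of norms in the integrand by the scalar product. By Lemma \ref{semi} a), the integral becomes
\[
\int_0^\infty\langle\mathcal R_\varphi\,m(-t\Delta_\varphi)f,\vec g\rangle\frac{dt}t,\qquad
m(\lambda)=\frac{(1-e^{-2\lambda})^2(e^{-\lambda}-e^{-2\lambda})^2}{2\lambda^{5/2}}.
\]
By the spectral theorem, this equals $\langle\mathcal R_\varphi f,\vec g\rangle$ times the absolute constant $\int_0^\infty m(\lambda)\,d\lambda/\lambda\in(0,\infty)$.

For Theorem \ref{thmE}, let $\chi$ be the characteristic function of one coordinate of $\Theta_0+\Xi$. This vector is rotation invariant, so $\Phi_r$ has multiplier $\chi(r|\xi|)$. Plancherel's theorem gives
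\[
\int_0^\infty\langle\nabla^2\Phi_rf,\nabla\Phi_r\vec g\rangle\,r^2dr=\langle\mathcal Rf,\vec g\rangle\int_0^\infty s^2\chi(s)^2ds.
\]
The last integral is finite because $\Xi$ has a Gaussian summand. Each coordinate of $\Theta_0+\Xi$ has variance at most $2$, so $\chi(s)\ge1-s^2$. The integral is therefore at least $8/105$.
\end{proof}

\section{Sparse forms and ball averages}

\subsection{Sparse forms}

We need a martingale version of the mixed estimate of \cite{HP,HL}. We include a proof, since our filtrations have no regularity.

Let $(\F_i)_{i\ge0}$ be a filtration with conditional expectations $\E_i$. A decreasing sequence of events $\Omega_i\in\F_i$ is \emph{sparse} if $\PP(\Omega_{i+1}\mid\F_i)\le\frac12\one_{\Omega_i}$. Let $\omega>0$ be a random variable with $\omega$ and $\sigma$ integrable, and put $W_i=\E_i\omega$ and $\Sigma_i=\E_i\sigma$.

\begin{lemma}\label{sparse}
Let $(\Omega_i)$ be sparse, and suppose that on $\Omega_i$
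\[
W_i\Sigma_i^{p-1}\le K,\qquad W_i\le K_\omega e^{\E_i\log\omega},\qquad\Sigma_i\le K_\sigma e^{\E_i\log\sigma}.
\]
Let $\phi_i,\psi_i\ge0$ be adapted, with suprema $\phi^*,\psi^*$. Then
\[
\sum_i\E[\one_{\Omega_i}\Sigma_iW_i\phi_i\psi_i]\le CK^{1/p}\big(K_\sigma^{1/p}+K_\omega^{1/p'}\big)(\E\,\sigma\phi^{*p})^{1/p}(\E\,\omega\psi^{*p'})^{1/p'}.
\]
\end{lemma}

\begin{proof}
Passing to running maxima, we may assume that $\phi_i$ and $\psi_i$ increase. Put $\phi_{-1}=\psi_{-1}=0$. Then
\[
\phi_k\psi_k\le\sum_{i\le k}\phi_i(\psi_i-\psi_{i-1})+\sum_{i\le k}\psi_i(\phi_i-\phi_{i-1}).
\]
With $T_i=\sum_{k\ge i}\one_{\Omega_k}\Sigma_k$, the first sum contributes
\begin{equation}\label{first}
\E\Big[\omega\sum_i(\psi_i-\psi_{i-1})\phi_iT_i\Big]\le\E\big[\omega\,\psi^*\sup_i\phi_iT_i\big].
\end{equation}
Since $T_k^p-T_{k+1}^p\le p\one_{\Omega_k}\Sigma_kT_k^{p-1}$, we have
\[
\sup_i(\phi_iT_i)^p\le p\sum_k\one_{\Omega_k}\phi_k^p\Sigma_kT_k^{p-1}.
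\]
For $l\ge k$,
\[
\E_k[\omega(\one_{\Omega_l}\Sigma_l)^{p-1}]=\E_k[\one_{\Omega_l}W_l\Sigma_l^{p-1}]\le2^{k-l}K.
\]
Minkowski's inequality if $p\ge2$, or subadditivity if $p<2$, gives $\E_k[\omega T_k^{p-1}]\le CK$. Therefore
\[
\E\big[\omega\sup_i(\phi_iT_i)^p\big]\le CK\sum_k\E[\one_{\Omega_k}\phi_k^p\Sigma_k]=CK\sum_i\E[(\phi_i^p-\phi_{i-1}^p)T_i].
\]

On $\Omega_k$, Jensen's inequality gives $\Sigma_k\le K_\sigma(\E_k\sqrt\sigma)^2$. The sets $\Omega_k\setminus\Omega_{k+1}$ are disjoint, and each has $\F_k$-conditional probability at least $\frac12\one_{\Omega_k}$. So, by Doob's inequality,
\[
\E_iT_i\le2K_\sigma\,\E_i\sup_{k\ge i}(\E_k\sqrt\sigma)^2\le8K_\sigma\Sigma_i.
\]
Thus $\E[\omega\sup_i(\phi_iT_i)^p]\le CKK_\sigma\,\E\,\sigma\phi^{*p}$, and H\"older's inequality bounds \eqref{first}. The second sum is treated in the same way, with $(\omega,p,K)$ replaced by $(\sigma,p',K^{p'-1})$.
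\end{proof}

\subsection{Ball averages in high dimension}

In this subsection $\omega$ is a weight on $\R^n$, bounded above and away from $0$, and $Q=Q_p(\omega)$. Put $N=2\max\{p,p'\}$. For $\rho\ge n/2$, let $B_\rho=\{|y|^2\le\rho\}$, and define the probability density
\[
k_\rho(y)=Z_\rho^{-1}e^{-N(|y|^2-\rho)_+}=Z_\rho^{-1}\int_0^\infty Ne^{-Ns}\one_{B_{\rho+s}}(y)\,ds.
\]
Since $|B_{\rho+s}|\le e^s|B_\rho|$, we have $|B_\rho|\le Z_\rho\le2|B_\rho|$. Also $|B_\rho|\le e^{(\rho-n)/2}|\B|$. Hence
\begin{equation}\label{kernel}
k_\rho(y)\ge\frac{e^{(n-\rho)/2}}{2|\B|}e^{-N(|y|^2-\rho)_+},\qquad
\frac{\one_\B(y)}{2|\B|}\le k_n(y)\le\frac{e^{-N(|y|^2-n)_+}}{|\B|}.
\end{equation}
Comparing with the larger of the two balls gives
\[
\omega(x+B_{\rho+s})\,\sigma(x+B_{\rho+s'})^{p-1}\le Q|B_\rho|^pe^{ps}e^{ps'}.
\]
Integrate in $s$ against $Ne^{-Ns}$, raise to the power $1/(p-1)$, and integrate likewise in $s'$. This yields
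\begin{equation}\label{soft}
(\omega*k_\rho)(\sigma*k_\rho)^{p-1}\le2^pQ.
\end{equation}

Set $G=\log(\omega*k_n)$ and $\ell(c)=\langle\log\omega\rangle_{c+\B}$. Both are bounded and Lipschitz, and $G$ is $C^1$. The next lemma says that $G$ can have a large gradient only where $G-\ell$ is far below $\log Q$.

\begin{lemma}\label{grad}
There are $\eta,C>0$, depending only on $p$, such that for all $c,c'\in\R^n$
\[
G(c)+\eta|\nabla G(c)|^2\le\log Q+\ell(c')+C(1+|c-c'|^2).
\]
\end{lemma}

\begin{proof}
We may assume $c=0$. Put $\Lambda=\log Q+\ell(c')$.

\emph{Step 1: random centers.} Let $0\le\theta\le1/2$, $h\in\R^n$ and $\rho\ge(1-\theta)n$, and put $Y=h+\theta\Theta+\sqrt\theta\,\Gamma$. We claim that
\begin{multline}\label{random}
\E\log(\omega*k_\rho)(Y)\le\Lambda+\frac{p-1}2\big(\rho-(1-\theta)n\big)\\
+C\big(1+|c'|^2+|h|^2+\theta^2n+\sqrt{\theta n}\big).
\end{multline}
Let $\zeta_Y$ be the conditional density of $\Theta$ given $Y$. By Jensen's inequality,
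\[
\log(\sigma*k_\rho)(Y)\ge\E\big[\log\sigma(c'+\Theta)+\log k_\rho(c'+\Theta-Y)-\log\zeta_Y(\Theta)\,\big|\,Y\big].
\]
The quantity $\E\log\zeta_Y(\Theta)+\log|\B|$ is the mutual information of $\Theta$ and $Y$. It vanishes if $\theta=0$. Otherwise it is at most the mean relative entropy of $\mathcal N(h+\theta\Theta,\theta I)$ with respect to $\mathcal N(h,\theta I)$, which is $\theta\,\E|\Theta|^2/2\le\theta n/2$. Using \eqref{kernel}, we get
\[
\E\log(\sigma*k_\rho)(Y)\ge-\frac{\ell(c')}{p-1}-\log2-\frac{\rho-(1-\theta)n}2-N\,\E(|c'+\Theta-Y|^2-\rho)_+.
\]
Write $v=c'-h$, so that $c'+\Theta-Y=v+(1-\theta)\Theta-\sqrt\theta\,\Gamma$. Since $|\Theta|^2\le n$ and $\rho\ge(1-\theta)n$,
\[
|c'+\Theta-Y|^2-\rho\le|v|^2+\theta^2n+\theta(|\Gamma|^2-n)+2|v\cdot\Theta|+2|v\cdot\Gamma|+2\sqrt\theta\,|\Theta\cdot\Gamma|.
\]
The positive part has mean at most $|v|^2+\theta^2n+4|v|+4\sqrt{\theta n}$. Now \eqref{soft} gives \eqref{random}.

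\emph{Step 2: the far region.} Let $\rho\ge2n$. For $|y|^2\ge\rho$, \eqref{kernel} gives $k_n(y)\le2e^{(1/2-N)(\rho-n)}k_\rho(y)$. Apply \eqref{random} with $\theta=0$ and $h=0$. Since $N-p/2\ge1$,
\begin{equation}\label{far}
\log\int_{|y|^2\ge\rho}\omega k_n\le\Lambda+C(1+|c'|^2)-\rho/2.
\end{equation}

\emph{Step 3: caps.} Let $e$ be a unit vector, $0\le a<\sqrt{2n}$, and $D=\{y\cdot e\ge a,\ |y|^2\le2n\}$. With $0<\tau\le1/3$ to be chosen, take
\[
h=\tau ae,\qquad s=\tau a^2/6,\qquad\theta=s/n\le\tau/3,\qquad\rho=n-s.
\]
For $y\in D$, \eqref{kernel} gives
\[
\log\frac{k_\rho(y-Y)}{k_n(y)}\ge\frac s2-\log2-N\big(|Y|^2-2Y\cdot y+s\big)_+.
\]
We have $|Y|^2\le3(\tau^2a^2+\theta s+\theta|\Gamma|^2)$ and $h\cdot y\ge\tau a^2$. Also $3\tau^2a^2+6s\le2\tau a^2$. Therefore
\[
|Y|^2-2Y\cdot y+s\le3\theta(|\Gamma|^2-n)-2(Y-h)\cdot y.
\]
As $|y|^2\le2n$, the right side has $L^2$ norm at most $C\sqrt s$. Jensen's inequality for the normalized measure $\one_D\omega k_n\,dy$ now gives
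\[
\E\log(\omega*k_\rho)(Y)\ge\log\int_D\omega k_n+\frac s2-C(1+\sqrt s).
\]
In \eqref{random} we have $\rho=(1-\theta)n$ and $|h|^2+\theta^2n\le7\tau s$. Fix $\tau$ so small that the corresponding term is at most $s/8$, and use $C\sqrt s\le s/8+2C^2$. We obtain
\begin{equation}\label{cap}
\log\int_D\omega k_n\le\Lambda+C(1+|c'|^2)-s/4.
\end{equation}

\emph{Step 4: the gradient.} Combine \eqref{cap}, for $e$ and $-e$, with \eqref{far} for $\rho=\max\{2n,a^2\}$. For every $a\ge0$,
\[
e^{-G(0)}\int_{|y\cdot e|\ge a}\omega k_n\le e^{m-\tau a^2/24},\qquad m:=\Lambda+C(1+|c'|^2)-G(0).
\]
Taking $a=0$ shows that $m\ge0$. The left side is also at most $1$, so integration in $a^2$ gives
\[
e^{-G(0)}\int(y\cdot e)^2\omega k_n\le24(m+1)/\tau.
\]
Finally, $|\partial_ek_n(y)|\le2N|y\cdot e|\,k_n(y)$. By the Cauchy-Schwarz inequality, $|\nabla G(0)|^2\le96N^2(m+1)/\tau$. This proves the lemma with $\eta=\tau/(96N^2)$.
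\end{proof}

Fix $x\in\R^n$ and $r>0$, and let $B(c)=x+r(c+\B)$. Put
\[
W=\Phi_r\omega(x),\quad\Sigma=\Phi_r\sigma(x),\quad\widetilde W=\|\langle\omega\rangle_{B(\cdot)}\|_{L^2(\nu)},\quad\widetilde\Sigma=\|\langle\sigma\rangle_{B(\cdot)}\|_{L^2(\nu)}.
\]
Then $W\le\widetilde W$ and $\Sigma\le\widetilde\Sigma$. The two $A_\infty$ ratios are
\[
a_\omega=We^{-\Phi_r\log\omega(x)},\qquad a_\sigma=\big(\Sigma e^{-\Phi_r\log\sigma(x)}\big)^{p-1}.
\]
Both are at least $1$, and $a_\omega a_\sigma=W\Sigma^{p-1}$. Let $\delta=\frac12\min\{p-1,1/(p-1)\}$.

\begin{proposition}\label{key}
There is $\varepsilon\in(0,1/2]$, depending only on $p$, such that for all $x$ and $r$
\[
\widetilde W\,\widetilde\Sigma^{p-1}\max\{a_\omega,a_\sigma\}^\delta\le CQ^{1+\delta}.
\]
\end{proposition}

\begin{proof}
By translation and dilation, assume $x=0$ and $r=1$. The estimate for $a_\sigma$ follows from the one for $a_\omega$, applied to $(\sigma,p')$ and raised to the power $p-1$. So we treat $a_\omega$.

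Let $\varsigma=3\varepsilon^2$, $\bar G=\int G\,d\nu$ and $\bar\ell=\int\ell\,d\nu=\Phi_1\log\omega(0)$. Let $\eta$ and $C_0$ be the constants of Lemma \ref{grad}, and put $\gamma=4p'\varsigma/\eta$. Choose $\varepsilon$ so that
\[
2\varsigma C_0\le1,\qquad8\alpha^2\varsigma\le\eta,\qquad\gamma\le\delta/2.
\]
Lemmas \ref{grad} and \ref{LS} b) give
\[
\int e^{G-\bar G+\eta|\nabla G|^2}d\nu\le e^m,\qquad m:=\log Q+C_0+\bar\ell-\bar G.
\]
Let $J=\int e^{\eta|\nabla G|^2/2}d\nu\in[1,\infty)$. For $|\theta|\le2\alpha$, Lemma \ref{LS} a) and Jensen's inequality give
\begin{equation}\label{mgf}
\int e^{\theta(G-\bar G)}d\nu\le J^{2\varsigma\theta^2/\eta}.
\end{equation}
By the Cauchy-Schwarz inequality and the case $\theta=-1$,
\[
J^2\le e^m\int e^{\bar G-G}d\nu\le e^mJ.
\]
Hence $J\le e^m$ and $m\ge0$.

By \eqref{kernel} and \eqref{soft}, $\langle\omega\rangle_{c+\B}\le2e^{G(c)}$ and $\langle\sigma\rangle_{c+\B}^{p-1}\le CQe^{-G(c)}$. Use \eqref{mgf} with $\theta=2$ and with $\theta=-2/(p-1)$:
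\[
\widetilde W\le2\exp\Big(\bar G+\frac{4\varsigma m}\eta\Big),\qquad
\widetilde\Sigma^{p-1}\le CQ\exp\Big(-\bar G+\frac{4\varsigma m}{(p-1)\eta}\Big).
\]
It follows that
\[
\widetilde W\widetilde\Sigma^{p-1}\le CQe^{\gamma m},\qquad a_\omega\le\widetilde We^{-\bar\ell}\le CQe^{-(1-\gamma)m}.
\]
Since $\gamma\le\delta(1-\gamma)$, the proposition follows.
\end{proof}

\section{Proof of the main results}\label{proofs}

We may assume that $f$ and $\vec g$ are not identically zero.

\subsection{Estimate on manifolds}

\begin{proof}[Proof of Theorem \ref{thmM}]
\emph{The process.} Fix $x\in X$ and $t_0>0$, and put $t_k=2^{-k}t_0$. Let $Z$ be the diffusion with generator $\Delta_\varphi$ started at $x$. Let $\beta$ be an independent standard Brownian motion on $\R$, and let $(\F_s)$ be the usual filtration of the pair. Define $l_1=0$ and
\[
b_k=\one\{\beta_{l_k+t_k}>\beta_{l_k}\},\qquad l_{k+1}=l_k+t_k(1+b_k),\qquad T=\lim_kl_k.
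\]
The $b_k$ are independent fair bits. Hence $T-l_{k+1}$ is uniform on $[t_k,2t_k]$, independently of $Z$ and $\F_{l_{k+1}}$. We regard $\omega,\sigma,f,|\vec g|$ as random variables by evaluating them at $Z_T$.

If $l_k\le s<l_{k+1}$, the conditional law of $T-s$ is supported in $[t_k,4t_k]$ and has density at most $1/t_k$. Thus $\E_sh(Z_T)\le3M_{t_k}h(Z_s)$ for $h\ge0$. By the strong Markov property, at every stopping time $\tau$,
\begin{equation}\label{martAp}
\E_\tau\omega\,(\E_\tau\sigma)^{p-1}\le K:=3^p\widehat Q_p(\omega).
\end{equation}
By Jensen's inequality, the other two hypotheses of Lemma \ref{sparse} then hold with $K_\omega=K$ and $K_\sigma=K^{1/(p-1)}$.

\emph{Two submartingales.} Let $s=l_k+t_k-u$ with $0<u\le t_k$. The martingale $y_s=\PP(b_k=1\mid\F_s)$ satisfies $dy_s=\varrho_s\,d\beta_s$, where
\[
\varrho_s=(2\pi u)^{-1/2}\exp\big(-(\beta_s-\beta_{l_k})^2/(2u)\big).
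\]
For these $s$, put
\begin{align*}
f_s&=\big[(1-y_s+y_sH_{t_k})H_uS_{t_k}f\big](Z_s),&\xi_s&=\big|d(1-y_s+y_sH_{t_k})H_uS_{t_k}f\big|(Z_s),\\
\vec g_s&=\big[(1-y_s+y_s\vec H_{t_k})\vec H_u\vec S_{t_k}\vec g\big](Z_s),&D_s&=\big[(I-\vec H_{t_k})\vec H_u\vec S_{t_k}\vec g\big](Z_s),
\end{align*}
and $\eta_s=\varrho_s|D_s|$. For $l_k+t_k\le s<l_{k+1}$, put
\[
f_s=H_{l_{k+1}-s}S_{t_k}f(Z_s),\qquad\vec g_s=\vec H_{l_{k+1}-s}\vec S_{t_k}\vec g(Z_s),\qquad\xi_s=\eta_s=0.
\]
Set also $\xi_s=\eta_s=0$ for $s\ge T$. The identity $S_{2t}=\frac12(I+H_t)H_tS_t$ and its analogue on forms show that $f_s$ and $|\vec g_s|$ are continuous on $[0,T)$. Moreover $f_s=\E_sf$, and Lemma \ref{semi} gives
\[
|f_s|\le U_s:=\E_s|f|,\qquad|\vec g_s|\le V_s:=\E_s|\vec g|.
\]

We claim that, up to each time $l_k$, the processes
\begin{equation}\label{submart}
f_s^2-\int_0^s\xi^2\qquad\text{and}\qquad|\vec g_s|^2-\int_0^s\eta^2
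\end{equation}
are submartingales. For the first, It\^o's formula gives $d\langle f\rangle_s\ge2\xi_s^2ds$. For the second, condition on $\F_{l_k}$ and take $s<s'$ in $[l_k,l_k+t_k)$. Average first over $Z$, using $H_{s'-s}|v|^2\ge|\vec H_{s'-s}v|^2$, and then over $\beta$:
\[
\E_s|\vec g_{s'}|^2\ge\E_s|\vec g_s-(y_{s'}-y_s)D_s|^2=|\vec g_s|^2+|D_s|^2\,\E_s\int_s^{s'}\varrho^2.
\]
Since $|D_s|$ is bounded and continuous, refining the partition proves the claim on this interval. On $[l_k+t_k,l_{k+1})$, the averaging over $Z$ alone suffices.

\emph{Stopping times.} The martingales $U$ and $V$ are continuous. Let $\tau_0=0$ and
\[
\tau_{i+1}=\inf\{s>\tau_i:U_s>4U_{\tau_i}\text{ or }V_s>4V_{\tau_i}\}.
\]
By the maximal inequality, the events $\Omega_i=\{\tau_i<\infty\}$ are sparse for the filtration $(\F_{\tau_i})$. By \eqref{submart}, optional stopping and monotone convergence,
\[
\E_{\tau_i}\int_{\tau_i}^{\tau_{i+1}}\xi^2\le16U_{\tau_i}^2,\qquad\E_{\tau_i}\int_{\tau_i}^{\tau_{i+1}}\eta^2\le16V_{\tau_i}^2.
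\]
Hence $\E\int_0^T\xi\eta\le16\sum_i\E[\one_{\Omega_i}U_{\tau_i}V_{\tau_i}]$.

Apply Lemma \ref{sparse} with $\phi_i=U_{\tau_i}/\E_{\tau_i}\sigma$ and $\psi_i=V_{\tau_i}/\E_{\tau_i}\omega$. These are martingales for the measures $\sigma\,d\PP$ and $\omega\,d\PP$, closed by $|f|/\sigma$ and $|\vec g|/\omega$. Doob's inequality and \eqref{martAp} give
\[
\E\int_0^T\xi_s\eta_s\,ds\le C\,\widehat Q_p(\omega)^\alpha(\E|f|^p\omega)^{1/p}(\E|\vec g|^{p'}\sigma)^{1/p'}.
\]

\emph{Conclusion.} Integrate over $x$ against $\mu_\varphi$, which is invariant for $Z$. By H\"older's inequality, the right side becomes at most $C\widehat Q_p(\omega)^\alpha\|f\|_{L^p(\omega)}\|\vec g\|_{L^{p'}(\sigma)}$.

On the left side, for fixed $k$ and $u$, we have $\E\varrho_s=(2\pi t_k)^{-1/2}$. Reflecting $\beta_s-\beta_{l_k}$ preserves $\varrho_s$ and exchanges $y_s$ with $1-y_s$. By the triangle inequality, the left side is therefore at least
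\[
\sum_{k\ge1}\frac1{2\sqrt{2\pi t_k}}\int_0^{t_k}\!\!\int_X|d(I+H_{t_k})H_uS_{t_k}f|\,|(I-\vec H_{t_k})\vec H_u\vec S_{t_k}\vec g|\,d\mu_\varphi\,du.
\]
Integrate over $t_0\in[R,2R]$ against $dt_0/t_0$, and let $R\to\infty$.
\end{proof}

\subsection{Estimate in Euclidean space}

\begin{proof}[Proof of Theorem \ref{thmE} when $\omega$ is bounded above and away from $0$]
Fix $x\in\R^n$ and $r_0>0$, and put $r_k=\varepsilon^kr_0$. Consider the walk
\[
Z_k=x+\sum_{i<k}r_i(\Theta_i+\varepsilon\Gamma_i),\qquad\F_k=\sigma(\Theta_i,\Gamma_i:i<k).
\]
We regard functions on $\R^n$ as random variables by evaluating them at $Z_\infty$. Then $\E_kh=\Phi_{r_k}h(Z_k)$. Write $f_k=\E_kf$ and $\vec g_k=\E_k\vec g$. Gaussian integration by parts in $\Gamma_k$ gives
\begin{align*}
\xi_k&:=(\varepsilon r_k)^2|\nabla^2\Phi_{r_k}f(Z_k)|=\big|\E_k[(f_{k+1}-f_k)(\Gamma_k\otimes\Gamma_k-I)]\big|,\\
\eta_k&:=\varepsilon r_k|\nabla\Phi_{r_k}\vec g(Z_k)|=\big|\E_k[(\vec g_{k+1}-\vec g_k)\otimes\Gamma_k]\big|.
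\end{align*}

\emph{Levels.} Let $W_k,\Sigma_k,\widetilde W_k,\widetilde\Sigma_k$ be the quantities of Proposition \ref{key} at $(Z_k,r_k)$, and let $a_k$ be the larger of the two $A_\infty$ ratios there. The proposition reads
\[
\widetilde W_k\widetilde\Sigma_k^{p-1}a_k^\delta\le Q_*^{1+\delta},\qquad Q_*=CQ_p(\omega).
\]
Since $a_k\le W_k\Sigma_k^{p-1}$, it follows that $a_k\le Q_*$. For an integer $j\ge0$, say that $k$ has \emph{level} $j$ if $Q_*e^{-j-1}<a_k\le Q_*e^{-j}$. At such a time,
\begin{equation}\label{level}
W_k\Sigma_k^{p-1}\le Q_*e^{\delta(j+1)},\qquad
\max\Big\{\frac{\widetilde W_k}{W_k},\frac{\widetilde\Sigma_k}{\Sigma_k}\Big\}\le e^{2\alpha(j+1)}.
\end{equation}
The second bound holds because $(\widetilde W_k/W_k)(\widetilde\Sigma_k/\Sigma_k)^{p-1}\le(Q_*/a_k)^{1+\delta}$ and both factors are at least $1$.

Choose $1<q<\min\{p,p'\}$, depending only on $p$, with $2\alpha/q'\le\delta/(2p)$. Put $\kappa_j=e^{\delta(j+1)/(2p)}$ and
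\[
U_k=\Sigma_k^{1/q'}\big(\E_k|f|^q\sigma^{1-q}\big)^{1/q},\qquad V_k=W_k^{1/q'}\big(\E_k|\vec g|^q\omega^{1-q}\big)^{1/q}.
\]
By H\"older's inequality, $U$ and $V$ are positive supermartingales, with $\E_k|f|\le U_k$ and $\E_k|\vec g|\le V_k$.

\emph{One step.} Suppose that $k$ has level $j$ and $U_k\le\lambda$. Put $F(z)=(\lambda^2+|z|^2)^{1/2}$. We claim that
\begin{equation}\label{onestep}
\xi_k^2\le C\kappa_j\lambda\,\big(\E_kF(f_{k+1})-F(f_k)\big).
\end{equation}
By duality, $\xi_k=\E_k[(f_{k+1}-f_k)\Pi]$ with $\Pi=A\Gamma_k\cdot\Gamma_k-\operatorname{tr}A$, for some $\F_k$-measurable symmetric matrix $A$ of norm $1$. The variable $\Pi$ is a Gaussian polynomial of degree $2$ with $\E_k\Pi^2=2$. So its moments are bounded independently of $n$.

Average first over $\Theta_k$, which does not occur in $\Pi$, and then use the Cauchy-Schwarz inequality. This gives $\E_k[\sigma|\Pi|^{2q'}]\le C\widetilde\Sigma_k$. By H\"older's inequality and \eqref{level},
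\[
\E_k[|f_{k+1}|\Pi^2]\le\E_k[|f|\Pi^2]\le CU_k(\widetilde\Sigma_k/\Sigma_k)^{1/q'}\le C\kappa_j\lambda.
\]
Consequently
\[
\xi_k^2\le\E_k[F(f_{k+1})\Pi^2]\;\E_k\frac{|f_{k+1}-f_k|^2}{F(f_{k+1})}\le C\kappa_j\lambda\,\E_k\frac{|f_{k+1}-f_k|^2}{F(f_{k+1})}.
\]
For vectors $z,z'$ with $|z|\le\lambda$, Lagrange's identity gives
\[
F(z')-F(z)-\nabla F(z)\cdot(z'-z)\ge\frac{F(z)^2F(z')^2-(\lambda^2+z\cdot z')^2}{2F(z)^2F(z')}\ge\frac{|z'-z|^2}{4F(z')}.
\]
Taking $z=f_k$ and $z'=f_{k+1}$ proves \eqref{onestep}.

The same inequality holds for $\eta_k$ and $\vec g_k$ when $V_k\le\lambda$. In that case $\eta_k=\E_k[(\vec g_{k+1}-\vec g_k)\cdot\Pi]$ with $\Pi=A\Gamma_k$ and $|A|=1$. The moments of $|\Pi|$ are again bounded independently of $n$, and the proof is unchanged, with $\omega$ in place of $\sigma$.

\emph{Stopping times.} Fix $j$. Let $\tau_0$ be the first time of level $j$. Let $\tau_{i+1}$ be the first time $k>\tau_i$ of level $j$ with $U_k>4U_{\tau_i}$ or $V_k>4V_{\tau_i}$. By the maximal inequality for supermartingales, the events $\Omega_i=\{\tau_i<\infty\}$ are sparse.

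Use \eqref{onestep} with $\lambda=4U_{\tau_i}$ at the times of level $j$ in $[\tau_i,\tau_{i+1})$. The differences $\E_kF(f_{k+1})-F(f_k)$ are non-negative for every $k$. Their sum over $k\ge\tau_i$ has conditional mean at most $\E_{\tau_i}F(f)\le2\lambda$. Hence the sum of $\xi_k^2$ over these times has conditional mean at most $C\kappa_jU_{\tau_i}^2$. The same holds for $\eta$ and $V$, so
\[
\E\sum_{k\text{ of level }j}\xi_k\eta_k\le C\kappa_j\sum_i\E[\one_{\Omega_i}U_{\tau_i}V_{\tau_i}].
\]

By \eqref{level} and the definition of the levels, Lemma \ref{sparse} applies to $(\F_{\tau_i})$ with
\[
K=Q_*e^{\delta(j+1)},\qquad K_\omega=Q_*e^{-j},\qquad K_\sigma=(Q_*e^{-j})^{1/(p-1)}.
\]
The choice of $\delta$ gives
\[
K^{1/p}\big(K_\sigma^{1/p}+K_\omega^{1/p'}\big)\le CQ_p(\omega)^\alpha e^{-\delta j/p}.
\]
The process $(U_k/\Sigma_k)^q$ is a martingale for $\sigma\,d\PP$, closed by $(|f|/\sigma)^q$. Doob's inequality with exponent $p/q$ gives $\E[\sigma\sup_k(U_k/\Sigma_k)^p]\le C\,\E|f|^p\omega$. The analogous bound holds for $V_k/W_k$. Since $\sum_j\kappa_je^{-\delta j/p}\le C$, summing over the levels yields
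\[
\E\sum_k\xi_k\eta_k\le CQ_p(\omega)^\alpha(\E|f|^p\omega)^{1/p}(\E|\vec g|^{p'}\sigma)^{1/p'}.
\]

\emph{Conclusion.} Integrate over $x\in\R^n$. Translation invariance and H\"older's inequality give
\[
\varepsilon^3\sum_{k\ge0}r_k^3\int_{\R^n}|\nabla^2\Phi_{r_k}f|\,|\nabla\Phi_{r_k}\vec g|\,dx\le CQ_p(\omega)^\alpha\|f\|_{L^p(\omega)}\|\vec g\|_{L^{p'}(\sigma)}.
\]
Integrate over $r_0\in[\varepsilon R,R]$ against $dr_0/r_0$, and let $R\to\infty$. As $\varepsilon$ depends only on $p$, this is the desired estimate.
\end{proof}

\section{Enlarging the set of weights}\label{enlarge}

It remains to remove the bounds on $\omega$ in Theorem \ref{thmE}. Let $Q_p(\omega)<\infty$, and put $\omega_m=\min\{\max\{\omega,1/m\},m\}$ for $m\ge1$.

For two weights $u$ and $v$, we have $\max\{u,v\}\le u+v$, while the dual weight of $\max\{u,v\}$ lies below both dual weights. Hence $Q_p(\max\{u,v\})\le Q_p(u)+Q_p(v)$. Applying this once to $\omega$ and once to a dual weight gives
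\[
Q_p(\omega_m)\le2^pQ_p(\omega).
\]
The left side of the inequality in Theorem \ref{thmE} does not involve the weight. On the right side we let $m\to\infty$ by dominated convergence, since $\omega_m\le\omega+1$ and $\omega_m^{-1/(p-1)}\le\sigma+1$. This completes the proof of Theorem \ref{thmE}.

\begin{remark}[Sharpness]
The exponent $\alpha$ in \eqref{mainE} cannot be lowered, by Buckley's power weights \cite{Bu}. By Lemma \ref{semi} b), a smaller exponent in \eqref{mainM} would give a smaller exponent for $\widetilde Q_p$. This is impossible already on the line \cite{DPW,KT}. We have not optimized $C_p$.
\end{remark}

\begin{remark}[Geodesic balls]
Let $\varphi=0$ and $\dim X=n$, and put $B_i=B(x,2^i\sqrt t)$. The Li-Yau upper bound \cite{LY} and volume doubling bound the kernel of $M_t$ at $x$ by
\[
C_n\sum_{i\ge0}e^{-c4^i}\mu(B_i)^{-1}\one_{B_i}.
\]
Moreover $\langle\omega\rangle_{B_i}\langle\sigma\rangle_{B_j}^{p-1}\le2^{np(i+j)}Q_p(\omega)$. Hence $\widehat Q_p(\omega)\le C_{n,p}Q_p(\omega)$, and \eqref{mainM} covers every Muckenhoupt weight.

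This comparison depends on $n$. We do not know whether \eqref{mainE} holds, with geodesic balls and a dimension-free constant, on all manifolds with $\Ric\ge0$.
\end{remark}

\section{Case of the Gauss space}

Take $X=\R^n$ and $\varphi(x)=|x|^2/2$. Then $\Ric_\varphi=I$, the operator $\Delta_\varphi$ is the Ornstein-Uhlenbeck operator, and
\[
H_sh(x)=\E h\big(e^{-s}x+\sqrt{1-e^{-2s}}\,\Gamma\big).
\]

\begin{corollary}
The Gaussian Riesz vector satisfies $\|\mathcal R_\varphi\|_{L^p(\omega)\to L^p(\omega)}\le C_p\widehat Q_p(\omega)^\alpha$ in every dimension. For $n\ge2$ and $1<a<n$, the weight $\omega(x)=\min\{|x|,1\}^a$ has $\widehat Q_2(\omega)<\infty$ and $\widetilde Q_2(\omega)=\infty$.
\end{corollary}

\begin{proof}
The estimate is a case of Corollary \ref{coro}. In the example, implied constants may depend on $n$ and $a$. Since $a<n$, the formula for $H_s$ gives
\[
H_s\omega^{\pm1}(x)\asymp d_s(x)^{\pm a},\qquad d_s(x)=\min\big\{e^{-s}|x|+\sqrt{1-e^{-2s}},\,1\big\}.
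\]
For $s\in[t,4t]$ we have $d_s(x)\asymp d_t(x)$, uniformly in $x$ and $t$. Hence $\widehat Q_2(\omega)<\infty$.

Now let $0<t<1$. The part $s\ge1$ of the subordination integral gives $P_t\omega(0)\gtrsim t$. Lemma \ref{semi} b) gives $P_t\omega^{-1}(0)\gtrsim t^{-a}$. The product tends to infinity as $t\to0$.
\end{proof}

\end{document}
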